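\documentclass[11pt]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\No}{N}
\DeclareMathOperator{\wt}{wt}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
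\newcommand{\XX}{\mathbb{X}}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\exend}{\hfill $\Diamond$}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Gaps and holes in the $k$-free numbers]{On $k$-free numbers in
  algebraic number fields:\\[2mm] gaps, holes and densities on moving balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The $k$-free integers of a number field have a density with respect
  to balls around the origin. Since they also have arbitrarily large
  holes, these balls cannot be moved at will. We prove that the
  density and all patch frequencies persist on balls with centre $z$
  and radius at least $|z|^{\theta}$, for every
  $\theta > 1/\bigl(2k+2\sqrt{k(k-1)}\,\bigr)$. In particular, the
  gaps between consecutive square-free integers up to $x$ are
  $O(x^{0.1465})$, where the best previous exponent was just below
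  $1/5$. For $k$-free integers, the exponent $1/(2k+1)$ is replaced by
  one below $1/(4k-2)$. The main new tool states that an algebraic
  curve through many of the integral points near a hyperbola must
  contain all such points on a correspondingly long arc.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}\label{sec:intro}

Let $s_1<s_2<\ldots$ be the positive square-free integers. Their mean
spacing is $\pi^2/6$, but the Chinese remainder theorem produces gaps
$s_{n+1}-s_n$ of order $\log s_n/\log\log s_n$, as discussed by
Erd\H{o}s \cite{Erdos}. One expects that
\begin{equation}\label{eq:gap}
   s_{n+1}-s_n \, \ll \, s_n^{\theta+\varepsilon}
   \qquad \text{for every } \varepsilon>0
\end{equation}
holds with $\theta=0$, and Granville \cite{Gran} derived this from the
$abc$ conjecture. Unconditional progress has been slow. Roth
\cite{Roth} reached $\theta=3/13$ in 1951, and Richert \cite{Richert}
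obtained $2/9$ three years later. After several intermediate steps,
which are surveyed in \cite{FGT}, Filaseta and Trifonov \cite{FT}
arrived at $1/5$ in 1992. This value stood until Pandey \cite{Pandey}
lowered it by a small positive constant. For $k$-free integers with
$k\geq 3$, the exponent $1/(2k)$ of Halberstam and Roth \cite{HR} was
improved to $1/(2k+1)$ by Trifonov \cite{Tri}.

The same problem lies behind a basic restriction in the dynamical
theory of the set $V_k$ of $k$-free integers in a number field $K$.
Baake, Bustos and Nickel \cite{BBN} study the shift space generated by
$V_k$ for cyclotomic $K$, and their questions on its symmetries and
factors have since been answered for all number fields by Gundlach and
Kl\"{u}ners \cite{GK}. The density, the diffraction and the Mirsky
measure of $V_k$ are defined via balls that are \emph{tied} to a fixed
centre \cite{BMP,CV,BBN}. As stressed in \cite{BBN}, some condition of
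this kind is unavoidable, because balls that follow the holes of $V_k$
see only the empty set. It is then natural to ask how far the centre
of a ball of given radius may move before the statistics change. For
$K=\QQ$, any answer gives a bound of the form \eqref{eq:gap}.

Here, we show that the usual statistics are seen on every large ball
$B_r(z)$ with $r\geq |z|^{\theta}$, in every number field, provided
that
\begin{equation}\label{eq:theta}
   \theta \, > \, \theta_k \, \defeq \,
   \frac{1}{2}\Bigl(1-\sqrt{1-\tfrac{1}{k}}\,\Bigr)
   \, = \, \frac{1}{2k+2\sqrt{k(k-1)}} \, .
\end{equation}
The density comes with a power-saving error term
(Theorem~\ref{thm:main}). In particular, \eqref{eq:gap} holds with
\[
   \theta_2 \, = \, \frac{2-\sqrt{2}}{4} \, = \, 0.14644\ldots
\]
For cube-free integers, $1/7$ is replaced by $\theta_3=0.09175\ldots$,
and the known exponent is asymptotically halved as $k\to\infty$. For
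$K\ne\QQ$, we are not aware of an earlier result of comparable type.

\smallskip

As usual, the task is to count the integral points $(a,b)$ for which
$a$ is large and $a^k b$ is close to $z$. We start from the
determinant method of Bombieri and Pila \cite{BP}, in the approximate
form due to Heath-Brown \cite{HB09}. It has been applied to power-free
values of polynomials by Heath-Brown \cite{HB13}, by Reuss
\cite{Reuss}, and in the recent work \cite{OAI} on quartics. With
weighted polynomials of large degree, it shows that the points on any
sufficiently short arc lie on a curve of bounded degree. When $a^k b$
is known exactly, the admissible length of the arc is familiar from
the factoring algorithm in \cite{BDH}. Condition \eqref{eq:theta} says
that there are fewer arcs than integers in the ball.

The difficulty is that each curve might carry many points, and that no
loss can be afforded here. Curves that are linear in $b$ are dealt
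with by differentiation, in the spirit of the $abc$ theorem for
polynomials \cite{Mason}. For the other curves, the available bounds
on the number of points are too weak. Instead, we prove that a curve
with many points contains \emph{all} points of a longer arc. It then
has even more points, and the process can be repeated until a
contradiction is reached. A related repulsion effect for graphs of
polynomials underlies the major arcs of Huxley and Sargos \cite{HS}.
Our version applies to arbitrary curves. Its proof filters the
auxiliary polynomials by their order of vanishing along the curve, a
device known from Diophantine approximation \cite{CZ}, and combines
this with Heath-Brown's $p$-adic method \cite{HB02}.

\smallskip

We proceed as follows. Section~\ref{sec:prelim} fixes the notation and
isolates the contribution of large divisors. In
Section~\ref{sec:cells}, we pass to points near a hyperbola and
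construct the auxiliary curve. After an intermezzo on the points of a
single curve, in Section~\ref{sec:inter}, the central argument is
given in Section~\ref{sec:rich}, where it leads to the tail estimate
of Theorem~\ref{thm:tail}. The consequences for gaps, holes and the
Mirsky measure are drawn in Section~\ref{sec:gaps}.

\section{Preliminaries and known results}\label{sec:prelim}

Throughout, $k\geq 2$ is a fixed integer and $K$ is a number field of
degree $d\geq 1$, with ring of integers $\cO$, absolute norm $\No$ and
Dedekind zeta function $\zeta^{}_K$; see \cite{Neukirch} for
background. Ideals are always integral and non-zero. The set $V_k$
consists of the $x\in\cO$ that lie in $\fp^k$ for no prime ideal
$\fp$. All ideas of the proof are already present for $K=\QQ$.

We view $\cO$ as a lattice in the Minkowski space
$K\otimes\RR\simeq\RR^d$, with Euclidean norm $|\cdot|$ and closed
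balls $B_r(z)$, and scale the volume so that $\cO$ has density $1$.
The letter $\sigma$ runs through the $d$ embeddings of $K$ into $\CC$.
For $x\in K$, we set $\|x\|\defeq\max_{\sigma}|\sigma x|$, which is
comparable to $|x|$. We shall often use that a non-zero element $x$ of
an ideal $\fa$ satisfies $\prod_{\sigma}|\sigma x|\geq\No(\fa)\geq 1$.
All implied constants may depend on $K$ and $k$.

\begin{fact}\label{fact:ideals}
  There is a finite set of ideals\/ $\fc$ such that, for every ideal\/
  $\fa$, one of the products\/ $\fa\fc$ has a generator\/ $a$ with\/
  $|\sigma a|\asymp\No(\fa)^{1/d}$ for all\/ $\sigma$. Moreover,
  uniformly in\/ $\fa$, $z$ and\/ $r$,
\[
   \card\bigl(\fa\cap B_r(z)\bigr) \, = \, \frac{\vol(B_r)}{\No(\fa)}
   + O\Bigl(1+\bigl(r^d/\No(\fa)\bigr)^{1-1/d}\Bigr).
\]
\end{fact}

\begin{proof}
  The first claim follows from the finiteness of the class number and
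  Dirichlet's unit theorem. It shows that the lattice $\fa=a\fc^{-1}$
  has a fundamental parallelotope of diameter $O(\No(\fa)^{1/d})$. The
  error term bounds the number of its translates that meet the
  boundary of the ball.
\end{proof}

\begin{fact}\label{fact:divisors}
  Fix\/ $M\geq 1$, and let\/ $0\ne c\in\cO$ with\/ $\|c\|\leq X^M$.
  Then, uniformly as\/ $X\to\infty$, there are at most\/ $X^{o(1)}$
  divisors\/ $x$ of\/ $c$ with\/ $\|x\|\leq X^M$. Also, the number\/
  $\omega(c)$ of prime ideals that divide\/ $c$ satisfies\/
  $M^{\omega(c)}\leq X^{o(1)}$.
\end{fact}

\begin{proof}
  The classical divisor bound, applied to the norm of $c$, shows that
  at most $X^{o(1)}$ ideals divide $c$. There are at least
  $2^{\omega(c)}$ of them. By the unit theorem, each has
  $O\bigl((\log X)^{d-1}\bigr)$ generators $x$ with $\|x\|\leq X^M$.
\end{proof}

The large divisors are measured by the \emph{tail}
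\[
   T(z,r) \, \defeq \, \card\bigl\{(\fa,x) : \No(\fa)>r^{d/k}
   \text{ and } 0\ne x\in\fa^k\cap B_r(z)\bigr\}.
\]

\begin{lemma}\label{lem:moebius}
  Uniformly in\/ $z\in\RR^d$ and\/ $r\geq 2$, one has
\[
   \card\bigl(V_k\cap B_r(z)\bigr) \, = \,
   \frac{\vol(B_r)}{\zeta^{}_K(k)}
   + O\bigl(r^{d/k}+r^{d-1}\log r+T(z,r)\bigr).
\]
\end{lemma}

\begin{proof}
  With the M\"{o}bius function $\mu$ of $K$, the left-hand side equals
\[
   \sum_{\fa}\mu(\fa)\,
   \card\bigl(\fa^k\cap B_r(z)\setminus\{0\}\bigr).
\]
  The ideals of norm greater than $Y=r^{d/k}$ contribute at most
  $T(z,r)$. To the $O(Y)$ remaining ones, we apply
  Fact~\ref{fact:ideals}. The errors add up to $O(Y)$ for $d=1$, and
  to $O(Y+r^{d-1}\log r)$ for $d\geq 2$, because $k(1-1/d)\geq 1$ in
  the latter case. Completing the sum of the main terms costs
  $O(r^dY^{1-k})=O(Y)$.
\end{proof}

\section{Large divisors and points near a hyperbola}\label{sec:cells}

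We shall bound the tail by contradiction, which allows us to work with
fixed exponents. Consider real numbers $h$, $w$ and $v$ with
\begin{equation}\label{eq:exponents}
   \theta_k<h<\tfrac12 \, , \qquad h\leq w<\tfrac1k \, , \qquad
   v=1-kw \, .
\end{equation}
Since $\theta_k(1-\theta_k)=1/(4k)$, they satisfy
$h(1-h)>1/(4k)\geq wv$, and thus
\begin{equation}\label{eq:eta0}
   \eta^{}_0 \, \defeq \, \frac{wv}{1-h} \, < \, h \, .
\end{equation}
A \emph{critical sequence} consists of such exponents, a sequence of
real numbers $X\to\infty$ and, for each $X$, an element $z\in\cO$ with
$\|z\|\leq X$ and a finite set $S\subset\cO^2$ such that
\begin{itemize}\itemsep=2pt
\item[(S1)] $b\ne 0$ and $|\sigma a|=X^{w+o(1)}$, uniformly for
  $(a,b)\in S$ and all $\sigma$;
\item[(S2)] $\|a^kb-z\|\leq X^h$ for all $(a,b)\in S$;
\item[(S3)] $\card(S)\geq X^{dh-o(1)}$.
\end{itemize}

\begin{lemma}\label{lem:reduction}
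  Let\/ $\theta>\theta_k$. Suppose that there is no\/ $\delta>0$ such
  that\/ $T(z,r)\ll r^{d-\delta}$ holds uniformly for\/
  $r\geq\max\{2,|z|^{\theta}\}$. Then, a critical sequence exists.
\end{lemma}

\begin{proof}
  For each $n\in\NN$, there is a pair $(z',r)$ in the stated range
  with $T(z',r)>n\,r^{d-1/n}$. As the tail is bounded when $r$ and
  $z'$ are, we have $r\to\infty$.

  Let $M\in\NN$ be divisible by $\fc^k$ for all $\fc$ from
  Fact~\ref{fact:ideals}. To a pair $(\fa,x)$ counted by $T(z',r)$, we
  attach the generator $a$ from that fact and $b=Mx/a^k$, which is a
  non-zero element of $\cO$. Each $(a,b)$ arises $O(1)$ times. If
  $z\in\cO$ is closest to $Mz'$, we have $\|a^kb-z\|\leq M'r$ for some
  constant $M'$. Fix $h$ with $\theta_k<h<\min\{\theta,\frac12\}$, and
  define $X$ by $X^h=M'r$. Then, (S2) holds, and both $\|z\|$ and
  $\|a^kb\|$ are $O(X^{c})$ with $c=\max\{h,h/\theta\}<1$.

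  The norms $\No(\fa)$ lie in $O(\log X)$ dyadic ranges. Let $S$
  consist of the $(a,b)$ that come from the most populated one, so
  that (S3) holds. After passing to a subsequence, this range is of
  size $X^{dw+o(1)}$ for a fixed $w$ with $kw\leq c$, which gives
  (S1). Finally, each ideal of norm greater than $r^{d/k}$ occurs in
  $O(1)$ pairs, by Fact~\ref{fact:ideals}. Hence,
  $\card(S)\leq X^{dw+o(1)}$, and $w\geq h$ follows.
\end{proof}

From here to Proposition~\ref{prop:none}, we assume that a critical
sequence is given. Statements refer to sufficiently large $X$, and we
pass to subsequences when convenient. Implied constants may depend on
exponents and on bounds for degrees, but never on $X$. Note that
$\|b\|\leq X^{v+o(1)}$ on $S$. Also, a point of $S$ is determined by
its first coordinate. Indeed, if $(a,b)$ and $(a,b')$ lie in $S$, we
have $\|b-b'\|\leq X^{h-kw+o(1)}<1$.

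Given a base point $(a_0,b_0)\in S$ and a fixed $\eta>0$, we define
the \emph{cell}
\[
   S(\eta) \, \defeq \,
   \bigl\{(a,b)\in S : \|a-a_0\|\leq X^{w-\eta}\bigr\}.
\]
The cells are nested, and they grow as $\eta$ decreases.

\begin{lemma}\label{lem:base}
  For any finite set of positive numbers\/ $\eta$, the base point can
  be chosen such that\/ $\card S(\eta)\geq X^{d(h-\eta)-o(1)}$ holds
  for all of them.
\end{lemma}

\begin{proof}
  For each $\eta$, split $S$ into at most $X^{d\eta+o(1)}$ parts whose
  first coordinates have diameter at most $X^{w-\eta}$ with respect to
  $\|\cdot\|$. Discard the parts with less than $1/\log X$ times the
  average number of points. In total, $O(\card(S)/\log X)$ points are
  discarded, and any other point will do.
\end{proof}

Next, consider polynomials in two indeterminates, $\alpha$ and
$\beta$. The monomial $\alpha^i\beta^j$ is given the \emph{weight}
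$iw+jv$, and $\wt(G)$ is the largest weight of a monomial that occurs
in $G$. Let $E_D\subset K[\alpha,\beta]$ be spanned by the monomials
of weight at most $D$. Counting lattice points in a triangle shows
that their number and their total weight are
\begin{equation}\label{eq:count}
   N \, = \, \frac{D^2}{2wv}+O(D) \qquad\text{and}\qquad
   \frac{D^3}{3wv}+O(D^2) \, .
\end{equation}

Fix $\eta>0$ and an embedding $\sigma$. The substitution
\begin{equation}\label{eq:subst}
   \alpha \, = \, \sigma a_0+X^{w-\eta}s \, , \qquad
   \beta \, = \, (\sigma z+X^h t)\,\alpha^{-k}
\end{equation}
turns any $G\in\CC[\alpha,\beta]$ into a function of $(s,t)$ that is
holomorphic near the bidisc $|s|,|t|\leq 1$. We write $\|G\|_{\sigma}$
for the $\ell^2$-norm of its Taylor coefficients, which is also its
$L^2$-norm on the torus $|s|=|t|=1$. This is a Hermitian norm on
$\CC[\alpha,\beta]$.

\begin{lemma}\label{lem:norms}
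  The norm\/ $\|\cdot\|_{\sigma}$ has the following properties.
\begin{enumerate}\itemsep=2pt
\item For polynomials of bounded degree, one has\/
  $\|GG'\|_{\sigma}\asymp\|G\|_{\sigma}\|G'\|_{\sigma}$, together
  with\/ $|G(\sigma P)|\ll\|G\|_{\sigma}$ for all\/ $P\in S(\eta)$.
\item For fixed\/ $D\geq 1$, let\/ $\varGamma_{\sigma}$ be the square
  root of the Gram determinant of the monomials in\/ $E_D$. Then, for
  large\/ $X$,
\[
   \frac{\log\varGamma_{\sigma}}{\log X} \, \leq \,
   \Bigl(1-\sqrt{\eta/\eta^{}_0}\,\Bigr)\frac{D^3}{3wv}+O(D^2) \, ,
\]
  where the implied constant depends only on the exponents.
\end{enumerate}
\end{lemma}

\begin{proof}
  On the bidisc, we have $\alpha/\sigma a_0=1+o(1)$, and
  $G^{*}=(\alpha/\sigma a_0)^{k\deg_{\beta}G}\,G$ is a polynomial of
  bounded degree in $(s,t)$, with $(GG')^{*}=G^{*}G'^{*}$. On
  polynomials of bounded degree, all norms are equivalent and, by
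  compactness, multiplicative up to bounded factors. Since the points
  $\sigma P$ with $P\in S(\eta)$ correspond to points of the bidisc,
  this proves (1).

  Under \eqref{eq:subst}, a monomial in $E_D$ becomes
\[
   \alpha^i\beta^j \, = \, (\sigma a_0)^{i-kj}X^j
   \Bigl(1+\frac{X^{w-\eta}}{\sigma a_0}\,s\Bigr)^{i-kj}
   \Bigl(\frac{\sigma z}{X}+X^{h-1}t\Bigr)^{j},
\]
  where $|\sigma a_0|^{i-kj}X^j=X^{iw+jv+o(1)}$. So, the coefficient
  of $s^lt^m$ in $X^{-iw-jv}\alpha^i\beta^j$ has modulus at most
\[
   X^{o(1)}\bigl(X^{-\eta+o(1)}\bigr)^{l}\,X^{-m(1-h)},
\]
  uniformly in $l,m\geq 0$. Let $L\colon\CC^N\to\ell^2$ be the
  operator whose columns are these coefficient sequences, and list the
  numbers $l\eta+m(1-h)$, with multiplicity, as
  $\gamma_1\leq\gamma_2\leq\ldots$ If we delete the rows that belong
  to $\gamma_1,\ldots,\gamma_{n-1}$, the remaining operator has norm
  at most $X^{-\gamma_n+o(1)}$. This is thus a bound for the $n$-th
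  largest singular value of $L$.

  The number of $\gamma_n\leq D'$ is
  $D'^2/\bigl(2\eta(1-h)\bigr)+O(D'+1)$. By \eqref{eq:count}, we get
  $\gamma^{}_N=D\sqrt{\eta/\eta^{}_0}+O(1)$, and hence
\[
   \gamma_1+\dots+\gamma^{}_N \, = \, \tfrac23\,N\gamma^{}_N+O(D^2)
   \, = \, \sqrt{\eta/\eta^{}_0}\;\frac{D^3}{3wv}+O(D^2) \, .
\]
  As $\varGamma_{\sigma}$ is the product of the singular values of $L$
  and of the $N$ factors $X^{iw+jv}$, claim (2) follows from
  \eqref{eq:count}.
\end{proof}

\begin{prop}\label{prop:curve}
  If\/ $\eta>\eta^{}_0$, some non-zero polynomial of bounded degree
  vanishes on\/ $S(\eta)$.
\end{prop}

\begin{proof}
  Fix $D$ so large that the bound in Lemma~\ref{lem:norms}(2) is
  negative. Evaluate the $N$ monomials in $E_D$ at any $N$ points of
  $S(\eta)$, and let $\Delta\in\cO$ be the resulting determinant.
  Passing to an orthonormal basis and using Lemma~\ref{lem:norms}(1),
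  we find $|\sigma\Delta|\ll\varGamma_{\sigma}=o(1)$ for all $\sigma$,
  hence $\Delta=0$. So, evaluation on $S(\eta)$ is not injective on
  $E_D$.
\end{proof}

\section{Intermezzo: Integral points on a single curve}\label{sec:inter}

By a \emph{curve} $C$, we now mean the zero set of an absolutely
irreducible polynomial $F(\alpha,\beta)$. Its coefficients may depend
on $X$, while the set of monomials that occur in it does not. For
polynomials of bounded degree, this can be arranged by passing to a
subsequence.

If $C$ contains more than $(\deg F)^2$ points of $S$, B\'{e}zout's
theorem shows that $F$ is, up to a scalar, the only polynomial of
degree at most $\deg F$ that vanishes at them. By Cramer's rule, we
may and shall assume in this case that $F\in\cO[\alpha,\beta]$, and
that its coefficients $c$ satisfy $\|c\|\leq X^{O(1)}$.

We first dispose of the curves of simplest shape. The sorting of
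solutions by nearest roots that is used below is standard for
polynomial congruences; compare \cite{Stewart}.

\begin{lemma}\label{lem:simple}
  If\/ $F(0,\beta)$ is constant, or if\/ $\deg_{\beta}F\leq 1$, one
  has\/ $\card(S\cap C)\leq X^{o(1)}$.
\end{lemma}

\begin{proof}
  We may assume that $F$ is normalised as above. Since $ab\ne 0$ on
  $S$, it is not a multiple of $\alpha$ or $\beta$. It suffices to
  count first coordinates. If $F(0,\beta)=c$ is constant, then
  $c\ne 0$, and $a$ divides $c$ for every $(a,b)\in S\cap C$. So,
  Fact~\ref{fact:divisors} applies.

  It remains to consider $F=Q(\alpha)\beta-R(\alpha)$, with coprime,
  non-zero polynomials $Q$ and $R$. If $Q$ is not constant, $Q(a)$
  divides $R(a)$, hence also the non-zero resultant of $Q$ and $R$. By
  Fact~\ref{fact:divisors}, there are at most $X^{o(1)}$ values for
  $Q(a)$, and thus for $a$.

  Now, let $Q=q$ be constant, and set
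  $g(\alpha)=\alpha^kR(\alpha)/q-z$. This polynomial is not constant,
  and $\|g(a)\|\leq X^h$ holds on $S\cap C$. Fix $\varepsilon>0$. We
  sort the points of $S\cap C$ into classes in two steps.

  First, for each prime ideal $\fp\mid q$, we record a root of $R$, in
  an algebraic closure of $K_{\fp}$, that is nearest to $a$. Nothing
  is recorded when $R$ is constant. By Fact~\ref{fact:divisors}, there
  are at most $X^{o(1)}$ possible records. If $(a,b)$ and $(a',b')$
  have the same one, we claim that
\[
   B(y) \, \defeq \, R\bigl(a+(a'-a)y\bigr)/q \, \in \, \cO[y] \, .
\]
  Integrality has to be checked only at $\fp\mid q$, and for
  non-constant $R$. Let $\xi$ be the recorded root. As the claim is
  invariant under $y\mapsto 1-y$, we may assume
  $|a'-\xi|_{\fp}\leq|a-\xi|_{\fp}$. Then,
  $|a'-a|_{\fp}\leq|a-\xi'|_{\fp}$ holds for every root $\xi'$ of $R$,
  and
\[
   B(y) \, = \, b\,\prod_{\xi'}\Bigl(1+\frac{a'-a}{a-\xi'}\,y\Bigr)
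\]
  is indeed integral at $\fp$. Differentiating
  $g\bigl(a+(a'-a)y\bigr)=\bigl(a+(a'-a)y\bigr)^kB(y)-z$ at $y=0$, we
  obtain
\begin{equation}\label{eq:mason}
   (a'-a)\,g'(a) \, \in \, a^{k-1}\cO \, \subseteq \, a\,\cO \, .
\end{equation}

  Second, for each $\sigma$, we record a complex root $\xi$ of
  $\sigma g$ that is nearest to $\sigma a$. Among the points with this
  $\xi$, let $a^{*}$ maximise $\varrho=|\sigma a^{*}-\xi|$. We may
  assume $\varrho>0$, as there is only one such point otherwise. For
  $|\alpha-\xi|\leq 2\varrho$ and every root $\xi'$ of $\sigma g$, we
  have
\[
   |\alpha-\xi'| \, \leq \, 3\varrho+|\sigma a^{*}-\xi'|
   \, \leq \, 4\,|\sigma a^{*}-\xi'| \, .
\]
  Consequently, $\sigma g$ is $O(X^h)$ on this disc, and its
  derivative is $O(X^h/\varrho)$ for $|\alpha-\xi|\leq\varrho$. Cover
  the latter disc by $O(X^{2\varepsilon})$ discs of radius
  $\varrho X^{-\varepsilon}$, and also record one of them that
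  contains $\sigma a$.

  Altogether, there are at most $X^{2d\varepsilon+o(1)}$ classes. Two
  points of the same class satisfy \eqref{eq:mason} as well as
  $\|(a'-a)g'(a)\|\ll X^{h-\varepsilon}$. In view of (S1) and
  $w\geq h$, a comparison of norms gives $(a'-a)g'(a)=0$. So, each
  class has at most $\deg g$ elements. As $\varepsilon$ was arbitrary,
  the claim follows.
\end{proof}

For the other curves, we need the local step of the $p$-adic
determinant method from \cite{HB02}.

\begin{lemma}\label{lem:p-adic}
  Let\/ $0<\tau'<\tau$, and let\/ $S'\subseteq S\cap C$ have at
  least\/ $X^{d\tau-o(1)}$ elements. Then, there are a prime ideal\/
  $\fq$ with\/ $\No(\fq)\geq X^{d\tau'}$ and a subset\/
  $S''\subseteq S'$ such that the following holds for polynomials\/
  $G_1,\ldots,G_n\in K[\alpha,\beta]$ of bounded degree.
\begin{enumerate}\itemsep=2pt
\item If their coefficients are integral at\/ $\fq$, the determinant\/
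  $\det\bigl(G_i(P_l)\bigr)$ has\/ $\fq$-adic valuation at least\/
  $n(n-1)/2$, for all\/ $P_1,\ldots,P_n\in S''$.
\item If they are linearly independent modulo\/ $F$, this determinant
  is non-zero for some\/ $P_1,\ldots,P_n\in S''$.
\end{enumerate}
\end{lemma}

\begin{proof}
  Remove the $O(1)$ singular points of $C$ from $S'$. At each
  remaining point, a partial derivative of $F$ is a non-zero integer
  of norm $X^{O(1)}$. It lies in only $O(1)$ of the prime ideals with
  norm between $X^{d\tau'}$ and $2X^{d\tau'}$, whose number tends to
  infinity. Thus, for one such ideal $\fq$, at least half of the
  points reduce to non-singular zeros of $F$ modulo $\fq$. There are
  $O(\No(\fq))$ such zeros, so one of them is the reduction of all
  points of a set $S''$ with $\card(S'')\to\infty$.

  By Hensel's lemma, both coordinates of the points of $S''$ are given
  by power series, with $\fq$-adically integral coefficients, in a
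  single parameter $y$ of positive valuation. The same then holds for
  the $G_i$. When we expand the determinant multilinearly, only terms
  with $n$ distinct powers of $y$ survive. Their valuation is at least
  $0+1+\dots+(n-1)$, which is (1).

  In the situation of (2), a non-trivial linear combination of the
  $G_i$ has $O(1)$ zeros on $C$, by B\'{e}zout's theorem. So, the
  matrix of the values $G_i(P)$ with $P\in S''$ has rank $n$.
\end{proof}

Define the \emph{width} of a non-zero polynomial $G$ as
\[
   \nu(G) \, \defeq \, \max\,(i-kj)-\min\,(i-kj) \, ,
\]
where $\alpha^i\beta^j$ runs through the monomials that occur in $G$.
It is additive under multiplication. The next bound is a variant of
\cite[Thm.~15]{HB06}.

\begin{lemma}\label{lem:width}
  If\/ $\card(S\cap C)\geq X^{d\tau-o(1)}$ with\/ $\tau>0$, one has\/
  $\tau\,\nu(F)\leq h$.
\end{lemma}

\begin{proof}
  Assume $\nu=\nu(F)\geq 1$, and fix $J\in\NN$ and $0<\tau'<\tau$.
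  Consider the $\nu J$ polynomials $\alpha^i(\alpha^k\beta-z)^j$ with
  $0\leq i<\nu$ and $0\leq j<J$. A non-trivial linear combination of
  them is non-zero and of width less than $\nu$, hence not a multiple
  of $F$. Lemma~\ref{lem:p-adic} provides a non-zero determinant of
  their values that lies in $\fq^{\nu J(\nu J-1)/2}$. By (S1) and
  (S2), all its conjugates have modulus at most
  $X^{h\nu J^2/2+O(J)}$. Taking the norm gives
  $\tau'\nu^2J^2\leq h\nu J^2+O(J)$. Now, let $J\to\infty$ and
  $\tau'\to\tau$.
\end{proof}

We can summarise what is needed later as follows.

\begin{coro}\label{coro:shape}
  Suppose that\/ $\card(S\cap C)\geq X^{\varepsilon}$ for some fixed\/
  $\varepsilon>0$, and set\/ $\nu=\min\{\nu(F),2k\}$. Then,
\[
   k\leq\nu\leq 2k \, , \qquad \wt(F)\geq 2-\nu w \, ,
\]
  and every\/ $\tau>0$ with\/ $\card(S\cap C)\geq X^{d\tau-o(1)}$
  satisfies\/ $\tau\leq h/\nu$.
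\end{coro}

\begin{proof}
  As $F$ is not a multiple of $\beta$, we have $\max\,(i-kj)\geq 0$.
  By Lemma~\ref{lem:simple}, $F(0,\beta)$ is not constant, so
  $\min\,(i-kj)\leq -k$, and $\nu(F)\geq k$ follows. By the same
  lemma, $F$ contains a monomial $\alpha^i\beta^j$ with $j\geq 2$. Its
  weight is at least $2v=2-2kw$. This weight also equals $j+(i-kj)w$,
  which is at least $2-\nu(F)w$. The last claim follows from
  Lemma~\ref{lem:width}.
\end{proof}

\section{Curves with many points and the tail estimate}\label{sec:rich}

For $\eta<\eta^{}_0$, the proof of Proposition~\ref{prop:curve} does
not produce a curve through $S(\eta)$. However, if some curve already
contains many points of this cell, their congruences make up for the
deficit.

\begin{prop}\label{prop:capture}
  Let\/ $\eta,\tau>0$, and let\/ $C=\{F=0\}$ be a curve that contains
  at least\/ $X^{d\tau-o(1)}$ points of\/ $S(\eta)$. If
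\begin{equation}\label{eq:capture}
   \sqrt{\frac{\eta}{\eta^{}_0}} \; > \; 1-\frac{\tau\,\wt(F)}{2wv} \, ,
\end{equation}
  then\/ $S(\eta)\subseteq C$ for all large\/ $X$.
\end{prop}

\begin{proof}
  Suppose, to the contrary, that there is a point $P^{*}\in S(\eta)$
  with $F(P^{*})\ne 0$, for all $X$ in a subsequence. Write
  $e=\wt(F)$, fix $0<\tau'<\tau$ and a large $D$, and take $\fq$ and
  $S''$ from Lemma~\ref{lem:p-adic}, applied to $S'=S(\eta)\cap C$. We
  construct a non-zero algebraic integer from the filtration
\[
   E_D \,\supset\, F\,E_{D-e} \,\supset\, F^2E_{D-2e} \,\supset\, \cdots
\]
  For $0\leq j\leq D/e$, let $n_j$ be the dimension of
  $E_{D-je}/FE_{D-(j+1)e}$. If $\alpha^{i_0}\beta^{j_0}$ is a monomial
  of weight $e$, then $n_j$ is the number of monomials of weight at
  most $D-je$ that are not divisible by it. Hence,
\[
   n_j \, = \, \Bigl(\frac{i_0}{v}+\frac{j_0}{w}\Bigr)(D-je)+O(1)
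   \, = \, \frac{e\,(D-je)}{wv}+O(1) \, ,
\]
  which gives
\begin{equation}\label{eq:gain}
   \sum_j\frac{n_j(n_j-1)}{2} \, = \, \frac{e\,D^3}{6\,(wv)^2}+O(D^2) \, .
\end{equation}

  Call a basis $\cG$ of $E_D$ \emph{adapted} if it consists of
  polynomials $F^jG_{j,i}$, where $G_{j,1},\ldots,G_{j,n_j}$ lie in
  $E_{D-je}$ and represent a basis of $E_{D-je}/FE_{D-(j+1)e}$. Since
  weights are additive under multiplication, these $n_j$ polynomials
  are linearly independent modulo $F$. Start with one adapted basis,
  and use Lemma~\ref{lem:p-adic}(2) to fix points $P_{j,l}\in S''$,
  for $1\leq l\leq n_j$, such that
\begin{equation}\label{eq:Delta}
   \Delta \, \defeq \, \frac{1}{\det(\cG)}\,\prod_j\,
   \det\Bigl(F(P^{*})^j\,G_{j,i}(P_{j,l})\Bigr)_{1\leq i,l\leq n_j}
\end{equation}
  is non-zero. Here, $\det(\cG)$ is the determinant of $\cG$ relative
  to the monomial basis.

  With the points fixed, the number $\Delta\in K$ does not depend on
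  the adapted basis. Indeed, a change of adapted basis is block
  triangular. As $F$ vanishes at all $P_{j,l}$, the $j$-th factor in
  \eqref{eq:Delta} is multiplied by the determinant of the $j$-th
  diagonal block, while $\det(\cG)$ is multiplied by the product of
  these determinants. This remains true after an extension of scalars.
  Further, if we replace $F$ by $cF$ and keep $\cG$, then $G_{j,i}$
  becomes $c^{-j}G_{j,i}$, and $\Delta$ is again unchanged. We may
  thus estimate $\Delta$ with a different basis, and a different
  scaling of $F$, at each place of $K$.

  Let $\fp$ be a prime ideal, and let $\cO_{\fp}\subset K$ be the
  corresponding discrete valuation ring. Scale $F$ to be primitive
  over $\cO_{\fp}$. The filtration induces a flag of saturated
  submodules in $E_D\cap\cO_{\fp}[\alpha,\beta]$, so this free module
  has an adapted basis $\cG$. Then, $\det(\cG)$ is a unit, and all
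  $G_{j,i}$ have coefficients in $\cO_{\fp}$, by Gauss' lemma. Thus,
  $\Delta\in\cO_{\fp}$ for all $\fp$, which means $\Delta\in\cO$. For
  $\fp=\fq$, Lemma~\ref{lem:p-adic}(1) applies to each factor, and
  \eqref{eq:gain} leads to
\begin{equation}\label{eq:lower}
   \frac{1}{d}\sum_{\sigma}\frac{\log|\sigma\Delta|}{\log X}
   \, \geq \, \frac{\tau' e\,D^3}{6\,(wv)^2}-O(D^2) \, .
\end{equation}

  Next, extend scalars to $\CC$ via $\sigma$, and choose an adapted
  basis $\cG$ that is orthonormal for $\|\cdot\|_{\sigma}$. Then,
  $|\det(\cG)|=1/\varGamma_{\sigma}$. Since $P^{*}$ and all $P_{j,l}$
  lie in $S(\eta)$, Lemma~\ref{lem:norms}(1) shows that every matrix
  entry in \eqref{eq:Delta} is
\[
   \ll \, \|\sigma F\|_{\sigma}^{\,j}\,\|G_{j,i}\|_{\sigma}
   \, \asymp \, \|(\sigma F)^jG_{j,i}\|_{\sigma} \, = \, 1 \, .
\]
  So, $|\sigma\Delta|\ll\varGamma_{\sigma}$. For $X\to\infty$,
  Lemma~\ref{lem:norms}(2) and \eqref{eq:lower} now imply
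\[
   \frac{\tau' e\,D^3}{6\,(wv)^2} \, \leq \,
   \Bigl(1-\sqrt{\eta/\eta^{}_0}\,\Bigr)\frac{D^3}{3wv}+O(D^2) \, ,
\]
  with an implied constant that does not depend on $D$. Letting
  $D\to\infty$ and then $\tau'\to\tau$, we get a contradiction to
  \eqref{eq:capture}.
\end{proof}

By Lemma~\ref{lem:base}, we can arrange that the cell $S(h-\tau)$ has
at least $X^{d\tau-o(1)}$ points. To move on from such a cell to a
slightly larger one, we need \eqref{eq:capture} with $\eta=h-\tau$, in
the entire range left open by Corollary~\ref{coro:shape}.

\begin{lemma}\label{lem:ineq}
  For\/ $k\leq\nu\leq 2k$ and\/ $0\leq\tau\leq h/\nu$, one has
\[
   \sqrt{\frac{h-\tau}{\eta^{}_0}} \; > \; 1-\frac{\tau\,(2-\nu w)}{2wv} \, .
\]
\end{lemma}

\begin{proof}
  The left-hand side is concave in $\tau$, and the right-hand side is
  affine. For $\tau=0$, the claim is \eqref{eq:eta0}, so it remains to
  consider $\tau=h/\nu$. Set $u=kw=1-v$, together with
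  $\rho=4uv\leq 1$ and $c=4kh(1-h)>1$. After multiplication by $\rho$,
  the claim reads
\[
   \sqrt{\rho\,c\,(1-1/\nu)} \; > \; \rho-\frac{4kh}{\nu}+2hu \, .
\]
  Here, the two sides are concave and affine in $1/\nu$, respectively,
  which reduces us to $\nu=k$ and $\nu=2k$. In both cases, we use
  $c>1$ and $1/k<4h(1-h)$.

  For $\nu=k$, the left-hand side exceeds $\sqrt{\rho}\,(1-2h)$. The
  right-hand side is $\rho-2h(2-u)$, which is at most this number
  because $\rho\leq\sqrt{\rho}\leq 1\leq 2-u$.

  For $\nu=2k$, the left-hand side exceeds
  $\sqrt{\rho\,((1-h)^2+h^2)}$, while the right-hand side is
  $2v(2u-h)$. Its square, divided by $\rho$, equals
\[
   \frac{(1-u)(2u-h)^2}{u} \, = \, (1-h)^2+h^2
   -\Bigl((1-2u+h)^2-\frac{h^2(1-2u)}{u}\Bigr).
\]
  The last bracket is clearly non-negative for $u\geq\frac12$. For
  $u<\frac12$, this follows from $(1-2u+h)^2\geq 4h(1-2u)$ and
  $h\leq u$.
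\end{proof}

All ingredients are now in place.

\begin{prop}\label{prop:none}
  There is no critical sequence.
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:ineq} and compactness, there is an $\varepsilon>0$
  such that $h-\tau-\varepsilon>0$ and
\begin{equation}\label{eq:step}
   \sqrt{\frac{h-\tau-\varepsilon}{\eta^{}_0}} \; > \;
   1-\frac{\tau\,(2-\nu w)}{2wv}
\end{equation}
  hold for all $k\leq\nu\leq 2k$ and $0\leq\tau\leq h/\nu$. Set
  $S_i=S(h-i\varepsilon)$ for the integers $1\leq i<h/\varepsilon$. By
  Lemma~\ref{lem:base}, we can choose the base point such that
\begin{equation}\label{eq:rich}
   \card(S_i) \, \geq \, X^{di\varepsilon-o(1)}
\end{equation}
  holds for all these $i$.

  With $\tau=0$, Eq.~\eqref{eq:step} gives $h-\varepsilon>\eta^{}_0$.
  By Proposition~\ref{prop:curve}, a non-zero polynomial of bounded
  degree vanishes on $S_1$. Along a subsequence, one of its absolutely
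  irreducible factors, $F$ say, defines a curve $C$ that satisfies
\begin{equation}\label{eq:induction}
   \card(S_i\cap C) \, \geq \, X^{di\varepsilon-o(1)}
\end{equation}
  for $i=1$. Let $\nu$ be as in Corollary~\ref{coro:shape}.

  Assume that \eqref{eq:induction} holds for some $i$, and set
  $\tau=i\varepsilon$. The corollary gives $\tau\leq h/\nu$, so
  $S_{i+1}$ is defined, and it contains $S_i$. Since
  $\wt(F)\geq 2-\nu w$, Eq.~\eqref{eq:step} shows that
  Proposition~\ref{prop:capture} applies with
  $\eta=h-\tau-\varepsilon$. We get $S_{i+1}\subseteq C$, and
  \eqref{eq:rich} implies \eqref{eq:induction} for $i+1$. By
  induction, $i\varepsilon\leq h/\nu$ holds for all $i\in\NN$, which
  is impossible.
\end{proof}

Together with Lemma~\ref{lem:reduction}, this proves the following
result.

\begin{theorem}\label{thm:tail}
  For every\/ $\theta>\theta_k$, there is a\/ $\delta>0$ such that\/
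  $T(z,r)\ll r^{d-\delta}$ holds uniformly for all\/ $z\in\RR^d$ and\/
  $r\geq\max\{2,|z|^{\theta}\}$. \qed
\end{theorem}

\section{Gaps, holes and the Mirsky measure}\label{sec:gaps}

Inserting the tail estimate into Lemma~\ref{lem:moebius}, we arrive at
our main result.

\begin{theorem}\label{thm:main}
  Let\/ $K$ be a number field of degree\/ $d\geq 1$, let\/ $k\geq 2$,
  and let
\[
   \theta \, > \, \theta_k \, = \, \frac{1}{2k+2\sqrt{k(k-1)}} \, .
\]
  Then, there is a\/ $\delta>0$ such that
\[
   \card\bigl(V_k\cap B_r(z)\bigr) \, = \,
   \frac{\vol(B_r)}{\zeta^{}_K(k)}+O\bigl(r^{d-\delta}\bigr)
\]
  holds for all\/ $z\in\RR^d$ and all\/ $r\geq\max\{2,|z|^{\theta}\}$.
  Both\/ $\delta$ and the implied constant depend only on\/ $K$, $k$
  and\/ $\theta$. \qed
\end{theorem}

In particular, a ball $B_r(z)$ without points of $V_k$ has radius
$r\ll 1+|z|^{\theta}$. For $K=\QQ$, the theorem takes the following
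form.

\begin{coro}\label{coro:gaps}
  For every\/ $\varepsilon>0$, there is a\/ $\delta>0$ such that, for
  all\/ $x\geq 1$ and\/ $H\geq x^{\theta_k+\varepsilon}$, the
  interval\/ $(x,x+H]$ contains\/ $H/\zeta(k)+O(H^{1-\delta})$
  integers that are\/ $k$-free. So, the gaps between consecutive\/
  $k$-free integers up to\/ $x$ are\/ $O(x^{\theta_k+\varepsilon})$,
  and the square-free integers satisfy
\[
   s_{n+1}-s_n \, \ll_{\varepsilon} \, s_n^{(2-\sqrt{2}\,)/4+\varepsilon}.
\]
\end{coro}

\begin{proof}
  Apply Theorem~\ref{thm:main} with $z=x+H/2$, $r=H/2$ and some
  $\theta$ with $\theta_k<\theta<\min\{1,\theta_k+\varepsilon\}$. Its
  hypothesis holds as soon as $H$ is large.
\end{proof}

Let us return to the dynamical setting. Let $\XX_k$ be the closure of
$\{V_k-t : t\in\cO\}$ in $\{0,1\}^{\cO}$. The Mirsky measure
$\mu^{}_{\mathrm{M}}$ on $\XX_k$, compare \cite{CV,BBN}, is determined
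by its values
\begin{equation}\label{eq:mirsky}
   \mu^{}_{\mathrm{M}}\{\varLambda\in\XX_k : A\subseteq\varLambda\}
   \, = \, \prod_{\fp}
   \Bigl(1-\frac{\card(A\bmod\fp^k)}{\No(\fp)^k}\Bigr)
\end{equation}
for the finite sets $A\subset\cO$.

\begin{coro}\label{coro:mirsky}
  Let\/ $\theta>\theta_k$, and let\/ $W_n=\cO\cap B_{r_n}(z_n)$ with\/
  $r_n\to\infty$ and\/ $r_n\geq|z_n|^{\theta}$. Then, in the weak
  topology,
\[
   \lim_{n\to\infty}\,\frac{1}{\card(W_n)}\sum_{t\in W_n}
   \delta^{}_{V_k-t} \, = \, \mu^{}_{\mathrm{M}} \, .
\]
  In other words, every patch of\/ $V_k$ has the same frequency
  along\/ $(W_n)^{}_{n\in\NN}$ as along centred balls.
\end{coro}

\begin{proof}
  The indicator functions of the sets in \eqref{eq:mirsky} span a
  dense subspace of $C(\XX_k)$, so we only need the proportion of
  $t\in W_n$ with $t+A\subseteq V_k$. Fix $Y\geq 1$. The condition that
  $t+A$ avoids $\fp^k$ for all $\fp$ with $\No(\fp)\leq Y$ is periodic
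  in $t$. By the Chinese remainder theorem, its frequency converges to
  the corresponding partial product in \eqref{eq:mirsky}.

  For large $n$, we have $W_n+A\subseteq B_{2r_n}(z_n)$. By
  Fact~\ref{fact:ideals} and Theorem~\ref{thm:tail}, the number of
  $t\in W_n$ for which $t+A$ meets some $\fp^k$ with $\No(\fp)>Y$ is
\[
   \ll_A \; 1+\sum_{Y<\No(\fp)\leq(2r_n)^{d/k}}\frac{r_n^d}{\No(\fp)^k}
   \,+\,T(z_n,2r_n) \; \ll \; \frac{r_n^d}{Y}+o(r_n^d) \, .
\]
  The claim follows with $n\to\infty$ and then $Y\to\infty$.
\end{proof}

\begin{remark}
  Since we argued with sequences, the proof does not supply a
  numerical value for $\delta$. The exponent $\theta_k$, in contrast,
  has a transparent origin. It is the point where \eqref{eq:eta0}
  breaks down for $w=1/(2k)$, that is, for divisors $a^k$ of size
  about $\sqrt{X}$. The passage from auxiliary curves to points, in
  Sections~\ref{sec:inter} and~\ref{sec:rich}, has cost nothing in the
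  exponent.  \exend
\end{remark}

We end with two open questions. One expects Theorem~\ref{thm:main} to
hold for every $\theta>0$, and this remains unproved. Below
$\theta_k$, the cells in Proposition~\ref{prop:curve} can outnumber
the integers in the ball, so better bounds for points on curves would
not help by themselves. What is needed is a new way to treat divisors
$a^k$ of size about $\sqrt{X}$. In another direction, the proof of
Proposition~\ref{prop:capture} uses the hyperbola only through
Lemma~\ref{lem:norms}. It would be interesting to see what it gives
for other problems on integral points near curves, such as the
distribution of square-full numbers in short intervals.

\begin{thebibliography}{99}

\bibitem{BBN}
M.~Baake, \'{A}.~Bustos and A.~Nickel,
On $k$-free numbers in cyclotomic fields: entropy, symmetries and
topological invariants, arXiv preprint (2023).

\bibitem{BMP}
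M.~Baake, R.V.~Moody and P.A.B.~Pleasants,
Diffraction from visible lattice points and $k$th power free integers,
\textit{Discrete Math.} \textbf{221} (2000) 3--42.

\bibitem{BP}
E.~Bombieri and J.~Pila,
The number of integral points on arcs and ovals,
\textit{Duke Math. J.} \textbf{59} (1989) 337--357.

\bibitem{BDH}
D.~Boneh, G.~Durfee and N.~Howgrave-Graham,
Factoring $N=p^rq$ for large $r$,
in \textit{Advances in Cryptology -- CRYPTO '99}, LNCS 1666,
Springer, Berlin (1999), pp.~326--337.

\bibitem{CV}
F.~Cellarosi and I.~Vinogradov,
Ergodic properties of $k$-free integers in number fields,
\textit{J. Mod. Dyn.} \textbf{7} (2013) 461--488.

\bibitem{CZ}
P.~Corvaja and U.~Zannier,
On integral points on surfaces,
\textit{Ann. of Math.} \textbf{160} (2004) 705--726.

\bibitem{Erdos}
P.~Erd\H{o}s,
Some problems and results in elementary number theory,
\textit{Publ. Math. Debrecen} \textbf{2} (1951) 103--109.

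\bibitem{FGT}
M.~Filaseta, S.W.~Graham and O.~Trifonov,
Starting with gaps between $k$-free numbers,
\textit{Int. J. Number Theory} \textbf{11} (2015) 1411--1435.

\bibitem{FT}
M.~Filaseta and O.~Trifonov,
On gaps between squarefree numbers II,
\textit{J. London Math. Soc.} \textbf{45} (1992) 215--221.

\bibitem{Gran}
A.~Granville,
$ABC$ allows us to count squarefrees,
\textit{Int. Math. Res. Not.} (1998) 991--1009.

\bibitem{GK}
F.~Gundlach and J.~Kl\"{u}ners,
Symmetries of power-free integers in number fields and their shift
spaces, arXiv:2407.08438.

\bibitem{HR}
H.~Halberstam and K.F.~Roth,
On the gaps between consecutive $k$-free integers,
\textit{J. London Math. Soc.} \textbf{26} (1951) 268--273.

\bibitem{HB02}
D.R.~Heath-Brown,
The density of rational points on curves and surfaces,
\textit{Ann. of Math.} \textbf{155} (2002) 553--598.

\bibitem{HB06}
D.R.~Heath-Brown,
Counting rational points on algebraic varieties,
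in \textit{Analytic Number Theory}, LNM 1891,
Springer, Berlin (2006), pp.~51--95.

\bibitem{HB09}
D.R.~Heath-Brown,
Sums and differences of three $k$th powers,
\textit{J. Number Theory} \textbf{129} (2009) 1579--1594.

\bibitem{HB13}
D.R.~Heath-Brown,
Powerfree values of polynomials,
\textit{Quart. J. Math.} \textbf{64} (2013) 177--188.

\bibitem{HS}
M.N.~Huxley and P.~Sargos,
Points entiers au voisinage d'une courbe plane de classe $C^n$,
\textit{Acta Arith.} \textbf{69} (1995) 359--366.

\bibitem{Mason}
R.C.~Mason,
\textit{Diophantine Equations over Function Fields},
Cambridge University Press, Cambridge (1984).

\bibitem{Neukirch}
J.~Neukirch,
\textit{Algebraic Number Theory}, Springer, Berlin (1999).

\bibitem{OAI}
OpenAI,
Squarefree values of quartics and power-free values of polynomials,
preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Pandey}
M.~Pandey,
Squarefree numbers in short intervals, arXiv:2401.13981.

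\bibitem{Reuss}
T.~Reuss,
Power-free values of polynomials,
\textit{Bull. London Math. Soc.} \textbf{47} (2015) 270--284.

\bibitem{Richert}
H.-E.~Richert,
On the difference between consecutive squarefree numbers,
\textit{J. London Math. Soc.} \textbf{29} (1954) 16--20.

\bibitem{Roth}
K.F.~Roth,
On the gaps between squarefree numbers,
\textit{J. London Math. Soc.} \textbf{26} (1951) 263--268.

\bibitem{Stewart}
C.L.~Stewart,
On the number of solutions of polynomial congruences and Thue
equations, \textit{J. Amer. Math. Soc.} \textbf{4} (1991) 793--835.

\bibitem{Tri}
O.~Trifonov,
On gaps between $k$-free numbers,
\textit{J. Number Theory} \textbf{55} (1995) 46--59.

\end{thebibliography}

\end{document}
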